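\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\ep}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\noindent{\bf Proof. }}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{{\mathcal D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\alg}{{\mathfrak A}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pa}{\partial}
\newtheorem{thr}{\hspace*{-1.1mm}}[section]
\newcommand{\bt}{\begin{thr} {\bf Theorem. }}
\newcommand{\bp}{\begin{thr} {\bf Proposition. }}
\newcommand{\bc}{\begin{thr} {\bf Corollary. }}
\newcommand{\blem}{\begin{thr} {\bf Lemma. }}
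\newcommand{\bd}{\begin{thr} {\bf Definition. }}
\newcommand{\bex}{\begin{thr} {\bf Example. }\rm}
\newcommand{\et}{\end{thr}}

\begin{document}

\title{The causal geodesic flow of a Geroch--Traschen spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $g$ be a Lorentzian metric in dimension $n\ge4$ which is locally bounded together with its inverse and has locally square integrable first derivatives. We prove that if the trace-free Ricci tensor of $g$ is a measure, then $g$ has a unique, volume preserving flow of timelike geodesics, defined for almost all initial data, and that the geodesic flows of all regularizations of $g$ converge to it. If $g$ is continuous the same holds for null geodesics. The hypothesis is satisfied by every weak solution of the vacuum equations in this class and, more generally, whenever the null energy condition holds. No gauge condition or symmetry is required. A train of gravitational pulses shows that the hypothesis cannot be dropped.
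\end{abstract}

\section{Introduction}\label{intro}

Geroch and Traschen \cite{GT} observed that the curvature of a metric is a well-defined distribution as soon as the metric and its inverse are locally bounded and the Christoffel symbols are locally square integrable (see also \cite{LM,SV}). Their class has become the standard setting for weak solutions of Einstein's equations. Its continuous members appear in Christodoulou's formulation of strong cosmic censorship \cite{Chr}, and it is the regularity at which current work on the singularity theorems is aimed (cf.\ \cite{KRSV}). The geodesic equation of such a metric, however, is an ordinary differential equation with coefficients in $L^2$. Thus it is not clear that a weak solution of the field equations predicts the motion of test particles or of light.

The theory of nonlinear generalized functions approaches this problem by solving the geodesic equations of a net $(g_\eps)_\eps$ of smooth metrics \cite{curvature}. Kunzinger, Steinbauer and Vickers \cite{KSV} gave an intrinsic description of the resulting manifold-valued objects. They also introduced a notion of association which expresses that a generalized geodesic has a classical limit. Their example is the impulsive pp-wave, where the limit can be computed (\cite{geo2}). For a general metric it remains to be decided whether there is a limit, and whether it depends on the regularization.

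Classical uniqueness of geodesics fails below $C^{1,1}$ (\cite{Har}; see \cite{SS} for a survey). Lipschitz metrics have geodesics in the sense of Filippov \cite{St}, which are known to be unique for special families of impulsive waves (e.g., \cite{PSSS}). If a null set of initial data is discarded, the theory of DiPerna--Lions \cite{DL} and Ambrosio \cite{Amb} applies, but it requires Christoffel symbols of bounded variation. This is a full derivative more than is available here. For Newton's equation Champagnat and Jabin \cite{CJ} treat forces in $H^{3/4}\cap L^\infty$, and Bohun, Bouchut and Crippa \cite{BBC} treat forces whose gradient is a singular integral of a measure. Closest to our subject is the work of Jabin and Masmoudi \cite{JM} on massive charged particles in Minkowski space, driven by a free Maxwell field of regularity $L^2$.

In this paper we show that the field equations make up for the missing derivative. Suppose that the trace-free Ricci tensor of a Geroch--Traschen metric is a measure. Our main result (Theorem \ref{main}) states that
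(a) there is exactly one flow of timelike geodesics which compresses phase space volume by a locally bounded factor,
(b) this flow preserves volume, and
(c) it is the limit in measure of the geodesic flows of every regularization.
For continuous metrics the same three statements hold for null geodesics, with the invariant measure of the light cone bundle in place of volume. The hypothesis covers vacuum, integrable matter, thin shells, and all metrics satisfying the null energy condition (Proposition \ref{energy}). Nothing is assumed on the Weyl tensor.

Timelike geodesics are treated in Section \ref{timelike}. The potential felt by a particle obeys Poisson's equation up to a total derivative along the world line, and this derivative can be absorbed into the relative momentum of two particles. That massive particles do not resonate with waves is the idea behind \cite{BGP,JM}. We combine it with the logarithmic functional of Crippa and De Lellis \cite{CDL}, with unequal weights on position and momentum as in \cite{BBC}. Light rays do resonate with gravitational waves, and for them Poisson's equation only holds along wave fronts. In Section \ref{null} we therefore use the parabolic scaling of contact geometry, familiar from flows on the Heisenberg group \cite{KR}. The loss caused by the rotation of the wave front is recovered by averaging over its direction, which is just enough in four dimensions. In Section \ref{flow} the flow is constructed by the compactness method of \cite{Amb,ACF}. Finally, Section \ref{assoc} returns to association and shows that the curvature hypothesis is close to optimal. We first collect the notions we need.

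\section{Geroch--Traschen metrics and their geodesics}\label{prelim}

Throughout, $X$ is a smooth second countable Hausdorff manifold of dimension $n\ge4$, and $\alg$ denotes the algebra $L^\infty_\loc\cap H^1_\loc$. A {\em gt-metric} is a metric $g$ of signature $(-+\dots+)$ such that the components of $g$ and $g^{-1}$ belong to $\alg$. On a relatively compact coordinate domain $g$ takes values in a compact set $\KK$ of Lorentzian matrices, and smooth functions of $g$ belong to $\alg$. A distribution is called a {\em measure} if it is of order zero. We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$.

$M$ denotes the Hardy--Littlewood maximal operator. It is bounded on $L^2$, also when formed with parabolic balls (\cite{Stein}, Ch.\ I). For $f\in H^1$, possibly with values in a Hilbert space, we have the standard inequality
\begin{equation}\label{haj}
|f(x)-f(x')|\lesssim|x-x'|\,\big(M|\nabla f|(x)+M|\nabla f|(x')\big)
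\end{equation}
at all Lebesgue points $x,x'$ of $f$.

A distribution $T=\pa_cv^c+f$ with $v\in L^2_\loc$, $f\in L^1_\loc$ may be multiplied by $\phi\in\alg$ according to $\phi T:=\pa_c(\phi v^c)-v^c\pa_c\phi+\phi f$. This is the limit of $\phi_\eps T$ for mollifications $\phi_\eps$ of $\phi$. Hence it depends only on $\phi$ and $T$, and if $T$ is a measure so is $\phi T$, with local mass controlled by that of $T$ and by $\|\phi\|_\infty$.

We will deal with expressions $\pa_c(C^{cd}(g)\pa_dg)$, where the $C^{cd}(g_0)$ are linear maps on symmetric matrices depending smoothly on $g_0$. We call $C^{cd}(g_0)\xi_c\xi_d$ the {\em symbol} of the expression. If $C^{cd}=-C^{dc}$ the expression equals $\pa_c(C^{cd}(g))\pa_dg$. So the symbol determines the expression up to a function which is $O(|\pa g|^2)$, hence locally integrable. Up to such a function, multiplication by a smooth function of $g$ just multiplies the symbol. In this sense $\Ric_{ab}=\pa_c\Gamma^c_{ab}-\pa_a\Gamma^c_{cb}+O(|\pa g|^2)$ has the symbol
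\begin{equation}\label{ricsymb}
\gamma\mapsto r_{ab}=\tfrac12\big(-|\xi|_g^2\gamma_{ab}+\xi_a\xi^c\gamma_{cb}+\xi_b\xi^c\gamma_{ca}-\xi_a\xi_b\operatorname{tr}\gamma\big),
\end{equation}
where $|\xi|_g^2=\xi^c\xi_c$ and indices are moved with $g_0$. Trace-free parts are marked by a circle. Thus $\Ric^\circ=\Ric-\frac1n(g^{ab}\Ric_{ab})g$ has the symbol $\gamma\mapsto r^\circ$.

\bp\label{energy}
For a gt-metric $g$, each of the following conditions implies that $\Ric^\circ$ is a measure.
\begin{itemize}
\item[(i)] The Ricci tensor or the Einstein tensor is a measure.
\item[(ii)] (Null energy condition) $\Ric(N,N)\ge0$ for all local vector fields $N$ with components in $\alg$ and $g(N,N)=0$.
\item[(iii)] (Strong energy condition) $g$ is continuous and $\Ric(v,v)\ge0$ for all smooth local timelike vector fields $v$.
\end{itemize}
\et

\pr (i) is clear from the above remarks. Nonnegative distributions are measures, so (iii) implies (i) by polarization. As for (ii), the squares of the null vectors of $g_0$ span the trace-free symmetric tensors. Near any point of $\KK$ we may choose a basis of such squares depending smoothly on $g_0$. Using a partition of unity $\sum\chi_i^2=1$ on $\KK$ we obtain finitely many smooth maps $N_l$, $c_l$, with $N_l(g_0)$ null or zero, such that $S^\circ=\sum_lc_l(g_0)\,S(N_l(g_0),N_l(g_0))$ for all symmetric $S$ and all $g_0\in\KK$. Hence $\Ric^\circ=\sum_lc_l(g)\,\Ric(N_l(g),N_l(g))$ is a measure.
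\ep

We use the Hamiltonian form of the geodesic equation. Let $\OO$ be $T^*X$ without its zero section, let $H(x,p)=\frac12g^{ab}(x)p_ap_b$, and let $\Xi$ be the Hamiltonian vector field of $H$. A {\em geodesic} is a locally absolutely continuous curve $z=(x,p)$ in $\OO$ with $\dot z=\Xi(z)$ almost everywhere, i.e.,
\begin{equation}\label{geo}
\dot x=v:=g^{-1}(x)p,\qquad \dot p_c=\tfrac12\pa_cg_{ab}(x)v^av^b.
\end{equation}
Here we have fixed Borel representatives of $g$ and its derivatives. By (\ref{compr}) below their choice will be immaterial. Two cases are considered in parallel.
\begin{itemize}
\item[(T)] $\PP=\{H<0\}$, and $\nu$ is the symplectic volume on $\OO$.
\item[(N)] $g$ is continuous, $\PP=\{H=0\}\subseteq\OO$, and $\nu=\delta(H)\,dx\,dp$.
\end{itemize}
In (N), $\delta(H)\,dp$ is the Lorentz invariant measure on the light cone of each fiber. In both cases the projection to $X$ of the restriction of $\nu$ to a compact set has bounded density.

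\bd\label{ens}
Let $B$ be a compact subset of $\OO$ lying over a chart. An ensemble in $B$ is a finite Borel measure $P$ on $C([\tau_0,\tau_1],B)$ which is concentrated on geodesics and satisfies, for some $C$,
\begin{equation}\label{compr}
P\{z(\tau)\in A\}\le C\nu(A)\qquad(\tau\in[\tau_0,\tau_1],\ A\subseteq B\mbox{ Borel}).
\end{equation}
A coupling in $B$ is a finite Borel measure $\pi$ on pairs $(z,z')$ with $z(\tau_0)=z'(\tau_0)$, both of whose marginals are ensembles in $B$. It is called trivial if $z=z'$ holds $\pi$-almost everywhere.
\et

\blem\label{chain}
Let $P$ be an ensemble, $\tau_*\in[\tau_0,\tau_1]$, and let $f$ be an $H^1$-function on the chart with values in a separable Hilbert space. For $P$-almost every $z=(x,p)$ the function $f\circ x$ agrees almost everywhere, and at $\tau_*$, with an absolutely continuous function whose derivative is $\dot x\cdot\nabla f(x)$. In particular, $H(z(\tau))=H(z(\tau_*))$ for almost all $\tau$.
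\et

\pr Let $f_i\to f$ in $H^1$ with $f_i$ smooth. Since $\dot x$ is bounded, (\ref{compr}) shows that $f_i\circ x\to f\circ x$ and $\dot x\cdot\nabla f_i(x)\to\dot x\cdot\nabla f(x)$ in $L^1(d\tau\,dP)$, and that $f_i(x(\tau_*))\to f(x(\tau_*))$ in $L^1(dP)$. Now pass to a subsequence. The last claim follows by taking $f=g^{-1}$ and using (\ref{geo}).
\ep

Such compositions will always be identified with their absolutely continuous versions. {\em In Sections \ref{timelike}--\ref{flow}, $g$ is a gt-metric for which $\Ric^\circ$ is a measure.}

\section{Uniqueness of timelike geodesics}\label{timelike}

We are in case (T). Fix $B$ as in Definition \ref{ens}, with projection $B_0\subseteq\R^n$, and fix $c>0$. For $(x,p)\in B$ with $H(x,p)\le-c$ the pair $(g(x),g^{-1}(x)p)$ lies in a compact set $\Lambda$ of pairs $\lambda=(g_0,v)$, where $g_0$ is a Lorentzian matrix and $v$ is timelike for $g_0$. Write $A^{cd}(g_0)\xi_c\xi_d$ for the symbol of $\Ric^\circ$. The following lemma is the form of Poisson's equation mentioned in the introduction.

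\blem\label{division}
There are linear forms $k_\lambda(\xi)$ and $\ell_\lambda(\xi)$ on symmetric matrices, smooth in $\xi\ne0$ and in $\lambda$ near $\Lambda$, and homogeneous in $\xi$ of degrees $-2$ and $-1$, such that
$$\gamma(v,v)=k_\lambda(\xi)\big[A^{cd}(g_0)\xi_c\xi_d\gamma\big]+(v\cdot\xi)\,\ell_\lambda(\xi)\gamma$$
for all symmetric matrices $\gamma$.
\et

\pr Since $v$ is timelike, $e(\xi):=|\xi|_g^2+2(v\cdot\xi)^2/|g_0(v,v)|$ is positive definite. We compute with polynomials in $\xi$ and $1/e$, and write $\equiv$ for equality modulo multiples of $v\cdot\xi$. By (\ref{ricsymb}), $r(v,v)\equiv-\frac12e\,\gamma(v,v)$ and $r(\xi,\xi)=\frac12|\xi|^2_g\operatorname{tr}r$. The latter identity gives $r^\circ(\xi,\xi)\equiv(\frac12-\frac1n)\,e\operatorname{tr}r$. Therefore
$$\gamma(v,v)\equiv-\frac2e\Big(r^\circ(v,v)+\frac{2g_0(v,v)}{(n-2)\,e}\,r^\circ(\xi,\xi)\Big),$$
which is the claim.
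\ep

Let $\tilde g$ be the product of $g$ with a cut-off function equal to $1$ near $B_0$. Let $A^{cd}(x)$ be the product of $A^{cd}(g(x))$ with a cut-off function equal to $1$ near the support of $\tilde g$. Then $\tilde g$ and $A$ are compactly supported elements of $L^\infty\cap H^1(\R^n)$, and by hypothesis
\begin{equation}\label{mu}
\mu:=\pa_c(A^{cd}\pa_d\tilde g)
\end{equation}
is a finite measure. We also cut off $k_\lambda$ and $\ell_\lambda$ outside a neighborhood of $\Lambda$. Let $\HH$ be an $L^2$-Sobolev space of functions of $\lambda$, of order so large that it embeds into $C^2_b$. We set $f(x,v)=\frac12\nabla\tilde g_{ab}(x)v^av^b$, so that (\ref{geo}) reads $\dot p=f(x,v)$ over $B_0$.

\bp\label{decomp}
There are $G\in H^1(\R^n;\HH^n)$, a function $U\ge1$ in $L^2_\loc$ and functions $b_j\ge0$ with $\sup_j\|b_j\|_{1}<\infty$ having the following properties. Put $R_\lambda=f(\cdot,v)-v\cdot\nabla G_\lambda$. For $x,x'\in B_0$ outside a null set and all $\lambda=(g(x),v)\in\Lambda$ we have, with $y=x'-x$ and $W=U(x)+U(x')$,
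\begin{itemize}
\item[(i)] $|\nabla g(x)|+\|\nabla G(x)\|\le U(x)$ and $|g(x')-g(x)|+\|G(x')-G(x)\|\lesssim W|y|$,
\item[(ii)] $|R_\lambda(x')-R_\lambda(x)|\lesssim W^2|y|+\sum_{j\ge1}\min(|y|,2^{-j})\,(b_j(x)+b_j(x'))$.
\end{itemize}
\et

\pr Let $1=\sum_{j\ge0}\varphi_j(\xi)$ be a standard dyadic partition of unity. Define $G_\lambda$ by applying the Fourier multiplier $\frac12(1-\varphi_0(\xi))\,\xi\,\ell_\lambda(\xi)$ to $\tilde g$. This multiplier is of order zero, so $G\in H^1(\R^n;\HH^n)$ by Plancherel's theorem. Let $T_{\lambda,j}$ be the multiplier $-\frac i2\varphi_j(\xi)\,\xi\,k_\lambda(\xi)$. By Lemma \ref{division} and (\ref{mu}),
$$R_\lambda=\varphi_0(D)f+\sum_{j\ge1}R_{\lambda,j},\qquad R_{\lambda,j}=T_{\lambda,j}\big[\mu+\pa_c\big((A^{cd}(g_0)-A^{cd})\pa_d\tilde g\big)\big].$$
The series converges, for all $\lambda\in\Lambda$, at the common Lebesgue points of $\nabla\tilde g$ and $\nabla G$. Let $Z$ be the array obtained by applying all components of $\sum_{j\ge1}T_{\lambda,j}$ to all second derivatives of $\tilde g$. Its entries lie in $L^2(\R^n;\HH)$. We put
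$$U=1+M\big(|\nabla\tilde g|+\|\nabla G\|+\|Z\|\big).$$
Then (i) follows from (\ref{haj}). With $\omega_j(w)=2^{jn}(1+2^j|w|)^{-n-2}$ let
$$b_j(x)=\int\omega_j(x-w)\,\big(d|\mu|(w)+2^j|A(x)-A(w)|\,|\nabla\tilde g(w)|\,dw\big).$$
Since $\|A(\cdot+w)-A\|_2\le|w|\,\|\nabla A\|_2$, the $b_j$ are bounded in $L^1$.

We turn to (ii). The term $\varphi_0(D)f$ is Lipschitz. The derivatives of order $l\le2$ of the kernel of $T_{\lambda,j}$ are $O(2^{j(l-1)}\omega_j)$, uniformly in $\lambda$. As $A(g_0)=A(x)$, this gives
$$|R_{\lambda,j}(x)|\lesssim2^{-j}b_j(x),\qquad|R_{\lambda,j}(x')-R_{\lambda,j}(x)|\lesssim|y|\,b_j(x)\quad\mbox{if }2^j|y|\le1.$$
It remains to bound the sum of $R_{\lambda,j}(x')$ over $2^j|y|>1$. Write $A(g_0)=A(x')+(A(x)-A(x'))$. With $A(x')$ in place of $A(g_0)$ the $j$-th term is $O(2^{-j}b_j(x'))$. The remaining terms add up to a linear combination, with coefficients $O(|A(x)-A(x')|)$, of the entries of a high frequency part of $Z$, evaluated at $x'$. Such a part is $O(M\|Z\|(x'))$, and $|A(x)-A(x')|\lesssim W|y|$. So this contribution is $O(W^2|y|)$.
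\ep

\bt\label{uniqT}
Let $\pi$ be a coupling in $B$ such that $H(z(\tau))\le-c$ for almost all $\tau$ and $\pi$-almost all $(z,z')$. Then $\pi$ is trivial.
\et

\pr Write $z=(x,p)$, $z'=(x',p')$, $v=\dot x$, $v'=\dot x'$, and let $y$ and $W$ be as above. By Lemma \ref{chain} and (\ref{geo}), $\lambda(\tau)=(g(x(\tau)),v(\tau))$ is an absolutely continuous curve in $\Lambda$ with $|\dot\lambda|\lesssim W$. By the same lemma the corrected relative momentum
$$q=p'-p-\big(G_\lambda(x')-G_\lambda(x)\big)$$
is absolutely continuous and vanishes at $\tau_0$. Proposition \ref{decomp} (i) yields
$$|\dot y|=|v'-v|\lesssim|p'-p|+W|y|\lesssim|q|+W|y|.$$
Moreover,
\begin{eqnarray*}
\dot q&=&f(x',v')-f(x',v)-(v'-v)\cdot\nabla G_\lambda(x')\\
&&+\,R_\lambda(x')-R_\lambda(x)-\dot\lambda\cdot\big(\pa_\lambda G_\lambda(x')-\pa_\lambda G_\lambda(x)\big).
\end{eqnarray*}
The first line is $O(W|v'-v|)$. With $\beta_j=b_j(x)+b_j(x')$ we obtain
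$$|\dot q|\lesssim W|q|+W^2|y|+\sum_j\min(|y|,2^{-j})\,\beta_j.$$
For an integer $J\ge1$ put $N=2^{-J}+\sqrt J\,|y|+|q|$. Then
$$\frac{|\dot N|}N\lesssim\sqrt J+W^2+\frac1{\sqrt J}\sum_{j\le J}\beta_j+\sum_{j>J}2^{J-j}\beta_j.$$
We integrate with respect to $d\tau\,d\pi$ and use (\ref{compr}) for both marginals. The result is
$$\int\sup_\tau\log\big(1+2^J(|y|+|q|)\big)\,d\pi\lesssim\sqrt J.$$
Dividing by $J$ and letting $J\to\infty$ we conclude that $y=q=0$, and hence $z=z'$, for $\pi$-almost all pairs.
\ep

\section{Uniqueness of null geodesics}\label{null}

We now consider case (N). Near a given point of $\PP$ we choose coordinates $(t,x)=(t,\bar x,u)\in\R\times\R^m\times\R$, where $m=n-2\ge2$, and a compact neighborhood $B$ such that $dt$ is timelike and $n_0:=g^{-1}(dt,p)>0$, $p_u>0$ on $B$. The null covectors with $n_0>0$ are given by $p_t=-\hh(g,p_x)$, where $\hh$ is smooth for $p_x\ne0$ and homogeneous of degree one in $p_x$. We write $p_x=p_u\,(\eta,1)$, with $\eta$ ranging in a fixed closed ball of $\R^m$, and set
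$$h(t,x,\eta)=\hh(g(t,x),(\eta,1)),\qquad V=(h_\eta,\,h-\eta\cdot h_\eta),\qquad E=h_{\eta\eta}.$$
The derivatives along the wave front and their frequency variables are
$$\nabla^\eta=\nabla_{\bar x}-\eta\,\pa_u,\qquad\xi^\eta=\bar\xi-\eta\,\xi_u.$$
By (\ref{compr}) and since $\PP$ is closed in $\OO$, almost all curves of an ensemble in $B$ lie in $\PP$. When parametrized by $t$ they satisfy
\begin{equation}\label{ray}
\dot x=V,\qquad\dot\eta=-\nabla^\eta h,\qquad\dot p_u=-p_u\,\pa_uh.
\end{equation}
We call $z(t)=(x(t),\eta(t))$ a {\em ray}. Together with the initial covector it determines $p_u$ and the affine parameter, hence the geodesic. From (\ref{compr}) we get, for Borel functions $\phi\ge0$,
\begin{equation}\label{compr2}
\iint\phi(t,z(t))\,dt\,dP\lesssim\int\phi\;dt\,dx\,d\eta.
\end{equation}
All norms in this section refer to $dt\,dx\,d\eta$, and $\dv$ acts in $x$.

\blem\label{raych}
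There is a function $w(t,x,\eta)$, linear in $\pa g$ with coefficients smooth in $(g,\eta)$, such that for each $\eta$
\begin{equation}\label{poisson}
\mu:=\nabla^\eta\cdot(E\,\nabla^\eta h)-\pa_tw-\dv(Vw)
\end{equation}
is a measure in $(t,x)$, with mass locally bounded uniformly in $\eta$. Moreover, $E$ is positive definite.
\et

\pr Let $p=(-h,\eta,1)$. Then $g^{-1}p=n_0N$ with the null vector $N=(1,V)$. We differentiate the relation $g^{-1}(p,p)=0$ which defines $\hh$. Varying $g$ in the direction $\gamma$ changes $h$ by $-\frac12n_0\gamma(N,N)$. Differentiating twice in $p_x$ and using homogeneity gives
$$|\xi|_g^2=n_0\,E(\xi^\eta,\xi^\eta)\qquad\mbox{for spacetime covectors $\xi$ with }N\cdot\xi=0.$$
On this hyperplane $|\xi|_g^2$ is positive except on multiples of $p$. So $E$ is positive definite. Also, by (\ref{ricsymb}), the symbols of $\nabla^\eta\cdot(E\nabla^\eta h)$ and of $\Ric^\circ(N,N)$ both equal $-\frac12|\xi|_g^2\gamma(N,N)$ there. Their difference is therefore the product of $N\cdot\xi=\xi_t+V\cdot\xi_x$ with some $\ell^c(g,\eta)\xi_c\gamma$, where $\ell^c$ is smooth. We take $w=\ell^c(g,\eta)\pa_cg$.
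\ep

We multiply $h$ and $w$ by a cut-off function in $(t,x)$ equal to $1$ near the projection of $B$, and $E$ and $V$ by one equal to $1$ near the support of the first. Keeping the notation, (\ref{poisson}) now defines measures of bounded mass on $\R^n$. There is $\Gamma\in L^2(\R^n)$ which dominates, for all $\eta$, the first $(t,x)$-derivatives of $h$, $h_\eta$, $E$ and $V$.

Next we set up a parabolic frequency decomposition for each $\eta$. Put
$$x\oplus_\eta(y,s)=(\bar x+y,\,u+s-\eta\cdot y)\qquad(y\in\R^m,\ s\in\R).$$
Let $\varphi\in\D(\R^{m+1})$ be real, even and equal to $1$ near $0$, and let $S_j^\eta$ be the multiplier $\varphi(2^{-j}\xi^\eta,4^{-j}\xi_u)$ in $x$. Thus
\begin{equation}\label{kernel}
S_j^\eta f(x)=\int2^{j(m+2)}K(2^jy,4^js)\,f(x\oplus_\eta(y,s))\,dy\,ds
\end{equation}
with a Schwartz function $K$ of integral one. Let $\Delta_0=S^\eta_0$ and $\Delta_j=S^\eta_j-S^\eta_{j-1}$. We write $\Omega_jf$ for the right hand side of (\ref{kernel}) with $|f|$ in place of $f$ and $(1+|y|+|s|)^{-4n}$ in place of $K(y,s)$. Along a ray we define
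$$h_j(t,y)=\big(\Delta_jh(t,\cdot,\eta)\big)\big(x\oplus_\eta(y,0)\big),\qquad(x,\eta)=z(t).$$

\bp\label{decompN}
There are functions $a_j,b_j\ge0$ of $(t,x,\eta)$ with
$$\sum_j\|a_j\|_2^2<\infty,\qquad\|b_j\|_1\lesssim\sqrt{1+j},$$
such that along almost every ray of an ensemble $h_j=\pa_t\psi_j+r_j$, where $\psi_j(t,y)$ is a fixed smooth function of $t$, $z(t)$, $E(t,z(t))$ and $y$, and
$$|\pa_y^\alpha\psi_j|\lesssim2^{j(|\alpha|-2)}a_j(t,z(t)),\qquad|\pa_y^\alpha r_j|\lesssim2^{j(|\alpha|-2)}b_j(t,z(t))$$
for almost all $t$, all $|y|\le2^{-j}$ and all $|\alpha|\le2$.
\et

\pr For $j=0$ take $\psi_0=0$, $a_0=0$ and $b_0=\Omega_0h$. Let $j\ge1$, and let $\tilde\Delta_j$ be a smooth parabolic cut-off to a slightly larger annulus, equal to $1$ near the support of the multiplier $\Delta_j$.

{\em Step 1: Mollification.} Let $w_j=w*\varrho$, where $\varrho\ge0$ is a mollifier in $(t,x)$, and define $\mu_j$ by (\ref{poisson}) with $w_j$ in place of $w$. Then $\mu_j-\mu*\varrho$ is a sum of $x$-derivatives of functions which tend to zero in $L^1$ as $\varrho$ concentrates. Choosing $\varrho$ in dependence on $j$ we achieve $\|\tilde\Delta_j\mu_j\|_1\lesssim1$.

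{\em Step 2: Averaging over directions.} Let $\Pi_i$ be the sharp frequency cut-off to $|\xi^\eta|\le C_02^i$, with $C_0$ a large constant. For fixed $\xi=(\bar\xi,\xi_u)$ the set of $\eta$ in our ball which satisfy this inequality has measure
$$O\big(\min(1,2^i/|\xi|)^m\big)=O(4^i/|\xi|^2).$$
It is here that $m\ge2$ is used. By Sobolev's inequality in $\eta$, $\sup_\eta|\hat w_j(t,\xi,\eta)|$ is bounded in $L^2(dt\,d\xi)$ uniformly in $j$. So Plancherel's theorem gives, for the full spatial gradient,
\begin{equation}\label{angle}
\|\nabla\Pi_iw_j\|_2\lesssim2^i.
\end{equation}

{\em Step 3: The decomposition.} For a positive definite matrix $E_0$ let $T$ be the multiplier
$$T=\frac{4^je^{iy\cdot\xi^\eta}}{E_0(\xi^\eta,\xi^\eta)+i\xi_u}\,\Delta_j.$$
For $|y|\le2^{-j}$ and $E_0$ in a compact set it has the form $\sigma(2^{-j}\xi^\eta,4^{-j}\xi_u)$ with $\sigma$ in a bounded subset of $\D(\R^{m+1}\setminus0)$. Hence $|Tf|\lesssim\Omega_jf$ and $T=T\tilde\Delta_j=T\Pi_j$. The operators $2^{-j|\alpha|}\pa_y^\alpha T$ and $\pa_{E_0}T$ are of the same type, so it suffices to give the estimates for $\alpha=0$. The components of $\pa_\eta T$ are of the form $2^{-j}T'\pa_u$ with $T'$ again of this type.

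We evaluate at $(x,\eta)=z(t)$, $E_0=E(t,z(t))$ and put
$$\psi_j=-4^{-j}Tw_j,\qquad a_j=\Omega_j\tilde\Delta_jw_j.$$
Then $\|a_j\|_2\lesssim\|\tilde\Delta_jw\|_2$ is square summable. By construction $4^jh_j=T(\pa_u-\nabla^\eta\cdot E_0\nabla^\eta)h$. By Lemma \ref{chain}, $E_0$ is absolutely continuous, and $|\dot\eta|+|\dot E_0|\lesssim\Gamma$. Using the definition of $\mu_j$ and the chain rule we find, for $r_j=h_j-\pa_t\psi_j$,
\begin{eqnarray}
4^jr_j&=&T\big[\pa_uh-\mu_j+\nabla^\eta\cdot((E-E_0)\nabla^\eta h)\big]\nonumber\\
&&+\,\dot\eta\cdot\big((\pa_\eta T)w_j+T\pa_\eta w_j\big)+\dot E_0\cdot(\pa_{E_0}T)w_j\label{rj}\\
&&+\,V\cdot\nabla Tw_j-T\dv(Vw_j).\nonumber
\end{eqnarray}

{\em Step 4: The remainder.} We bound each line of (\ref{rj}) by a function of $(t,x,\eta)$ and let $b_j$ be the sum of these bounds. The first line is dominated by
$$\Omega_j\big[\,|\pa_uh|+|\tilde\Delta_j\mu_j|+2^j|E-E(x)|\,\Gamma\,\big](x).$$
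The mean displacement in $\Omega_j$ is $O(2^{-j})$, so this is bounded in $L^1$ as in the proof of Proposition \ref{decomp}. The second line is dominated by
$$\Gamma\cdot\Omega_j\big[\,2^{-j}|\pa_u\Pi_jw_j|+|\pa_\eta w_j|+|w_j|\,\big],$$
which is bounded in $L^1$ by (\ref{angle}).

For the third line we use the ordinary, isotropic dyadic decomposition in $x$ to write $V=V_{\le j}+\sum_{j<i\le2j}V_i+V_{>2j}$. Since $T$ only retains frequencies with $|\xi^\eta|\lesssim2^j$, under $T$ we may replace $V_iw_j$ by $V_i\Pi_iw_j$, and $V_{\le j}\cdot\nabla w_j$ by $V_{\le j}\cdot\nabla\Pi_jw_j$. The third line is therefore dominated by the value at $x$ of
$$\Omega_j\Big[|V_{\le j}-V(x)|\,|\nabla\Pi_jw_j|+|w_j\dv V_{\le j}|+4^j|V_{>2j}w_j|+\sum_{j<i\le2j}|\dv(V_i\Pi_iw_j)|\Big].$$
We have $\|V_{\le j}(\cdot+x_1)-V\|_2\lesssim|x_1|+2^{-j}$ and $\|V_{>2j}\|_2\lesssim4^{-j}$. Together with (\ref{angle}) this shows that the first three terms are bounded in $L^1$. Finally, again by (\ref{angle}),
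$$\|\dv(V_i\Pi_iw_j)\|_1\lesssim\|\nabla V_i\|_2+2^i\|V_i\|_2\lesssim\|\nabla V_i\|_2.$$
These numbers are square summable, so their sum over $j<i\le2j$ is $O(\sqrt j)$.
\ep

\bt\label{uniqN}
Every coupling in $B$ is trivial.
\et

\pr Let $\pi$ be a coupling. We consider the two rays $z=(x,\eta)$, $z'=(x',\eta')$ of a pair on their common $t$-interval, at whose left endpoint they agree. It suffices to show that they coincide on this interval. Quantities formed along $z'$ carry a prime, and the variable $t$ is suppressed. Define $y$, $s$, $\zeta$ by
$$x'=x\oplus_\eta(y,s),\qquad\zeta=\eta'-\eta.$$
From (\ref{ray}) and Taylor's formula in $\eta$ we obtain
\begin{eqnarray}
\dot y&=&h_\eta(x',\eta')-h_\eta(x,\eta),\nonumber\\
\dot\zeta&=&-\nabla^{\eta'}h(x',\eta')+\nabla^\eta h(x,\eta),\label{rel}\\
\dot s&=&h(x',\eta)-h(x,\eta)-y\cdot\nabla^\eta h(x,\eta)+O(|\zeta|^2).\nonumber
\end{eqnarray}
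Let $U_0$ be the sum of the maximal functions of $\Gamma$ in $x$ and in $u$ alone, and let $U=U_0+\sup_j\Omega_jU_0$, a function in $L^2(dt\,dx\,d\eta)$. For an integer $J\ge1$ put
$$W=U(z)+U(z')+\sum_j\min(1,2^{J-j})\,\big(a_j(z)+a_j(z')\big).$$
Since $(\|a_j\|_2)_j$ is square summable, (\ref{compr2}) gives
\begin{equation}\label{W}
\iint W^2\,dt\,d\pi=o(J)\qquad(J\to\infty).
\end{equation}

{\em Step 1: The equations at scale $\rho=2^{-k}$, $1\le k\le J$.} For a family $f=(f_j,f_j')_j$ of functions of $y$ we set
\begin{eqnarray*}
\cA_k[f]&=&\sum_{j\le k}\big(f_j(y)-f_j(0)-y\cdot\nabla f_j(0)\big)+\sum_{j>k}\big(f'_j(0)-f_j(0)-y\cdot\nabla f_j(0)\big),\\
\cB_k[f]&=&\sum_{j\le k}\big(\nabla f_j(y)-\nabla f_j(0)\big)+\sum_{j>k}\big(\nabla f'_j(0)-\nabla f_j(0)\big).
\end{eqnarray*}
We claim that, whenever $|y|\le\rho$,
\begin{equation}\label{scale}
\begin{array}{rcl}
\dot s&=&\cA_k[h]+O\big(|\zeta|^2+W(\rho|\zeta|+|s|)\big),\\[1mm]
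\dot\zeta&=&-\cB_k[h]+O\big(W(|\zeta|+|s|/\rho)\big).
\end{array}
\end{equation}
Put $\Sigma^\eta=S^\eta_kh(\cdot,\eta)$. Moving a point $x_1$ by $\sigma$ in the $u$-direction changes $h$ by $O(|\sigma|U_0(x_1))$. Hence (\ref{kernel}), and the corresponding formula for $\nabla^\eta S_k^\eta$ with the differentiated kernel, give for $|y|\le\rho$ and arbitrary $s$
$$\Sigma^\eta(x')=\sum_{j\le k}h_j(y)+O(W|s|),\qquad\nabla^\eta\Sigma^\eta(x')=\sum_{j\le k}\nabla h_j(y)+O(W|s|/\rho).$$
Next we compare $\Sigma^\eta$ with $\Sigma^{\eta'}$ at $x'$. In (\ref{kernel}), passing from $x'\oplus_{\eta'}(y_1,s_1)$ to $x'\oplus_\eta(y_1,s_1)$ is a move by $\zeta\cdot y_1$ in the $u$-direction. Furthermore, the gradient of $h(\cdot,\eta')-h(\cdot,\eta)$ is $O(|\zeta|\Gamma)$, and (\ref{haj}) applies to this difference. It follows that
\begin{eqnarray*}
h(x',\eta)-\Sigma^\eta(x')&=&h(x',\eta')-\Sigma^{\eta'}(x')+O(W\rho|\zeta|),\\
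\nabla^\eta\Sigma^\eta(x')&=&\nabla^{\eta'}\Sigma^{\eta'}(x')+O(W|\zeta|).
\end{eqnarray*}
Finally, $h(x,\eta)=\sum_jh_j(0)$ and $h(x',\eta')-\Sigma^{\eta'}(x')=\sum_{j>k}h_j'(0)$. The corresponding identities for the derivatives along the wave fronts hold almost everywhere. Inserting all this into (\ref{rel}) proves (\ref{scale}).

{\em Step 2: Corrected variables.} Let $L\ge1$ and put
$$Y_k=\Big(\frac y\rho,\ \frac{\zeta+\cB_k[\psi]}{L\rho},\ \frac{s-\cA_k[\psi]}{L\rho^2}\Big).$$
By Proposition \ref{decompN} and (\ref{compr2}), the series $\sum\psi_j(t,0)$, $\sum\nabla\psi_j(t,0)$ and their $t$-derivatives converge in $L^1(dt\,d\pi)$, and so do their primed versions. Thus for almost every pair a subsequence of the partial sums converges in $W^{1,1}$. Hence $Y_k$ is absolutely continuous, may be differentiated termwise, and vanishes at the initial time.

Put $\beta_j=b_j(z)+b_j(z')$. For $|y|\le\rho$, Proposition \ref{decompN} and Taylor's formula yield
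\begin{equation}\label{psibound}
\rho^{-2}|\cA_k[\psi]|+\rho^{-1}|\nabla_y\cA_k[\psi]|+\rho^{-1}|\cB_k[\psi]|+|\nabla_y\cB_k[\psi]|\lesssim W,
\end{equation}
$$\rho^{-2}|\cA_k[r]|+\rho^{-1}|\cB_k[r]|\lesssim e_k:=2^k|y|\sum_{j\le k}\beta_j+\sum_{j>k}2^{k-j}\beta_j.$$
Suppose that $|Y_k|\le1$. Then $|y|\le\rho$, $|\zeta|\lesssim(L+W)\rho$ and $|s|\lesssim(L+W)\rho^2$. Since $h_\eta$ is bounded, (\ref{rel}) and (\ref{haj}) give
$$|\dot y|\lesssim|\zeta|+W|y|+\min(1,W|s|)\le|\zeta|+W|y|+(W|s|)^{1/2}\lesssim(L+W)\rho.$$
Now $\frac d{dt}\cA_k[\psi]=\cA_k[h]-\cA_k[r]+\dot y\cdot\nabla_y\cA_k[\psi]$, and likewise for $\cB_k$. So the terms $\cA_k[h]$ and $\cB_k[h]$ of (\ref{scale}) cancel in $\dot Y_k$, and we arrive at
\begin{equation}\label{Ydot}
|\dot Y_k|\lesssim\frac{(L+W)^2+e_k}L\qquad\mbox{whenever }|Y_k|\le1.
\end{equation}

{\em Step 3: Counting scales.} Choose a smooth $\chi$ with $0\le\chi\le1$, $\chi(Y)=1$ for $|Y|\le\frac12$ and $\chi(Y)=0$ for $|Y|\ge1$. The function $\FF=\sum_{k=1}^J\chi(Y_k)$ initially has the value $J$. Only those $k$ with $\frac12\le|Y_k|\le1$ contribute to $\dot\FF$.

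By (\ref{psibound}) there is $c_0>0$ such that for $W\le c_0L$ and $|y|\le2^{-k}$ the vector $Y_k$ is within distance $\frac14$ of
$$Y_k^0=(2^ky,\ 2^k\zeta/L,\ 4^ks/L).$$
As $|Y^0_{k+1}|\ge2|Y_k^0|$, at most three values of $k$ contribute in this case. If $W>c_0L$ we simply bound their number by $J$. In either case the sum of the $e_k$ over all $k\le J$ with $2^k|y|\le1$ is $O(\sum_j\min(1,2^{J-j})\beta_j)$. Thus (\ref{Ydot}) implies
$$|\dot\FF|\lesssim L+\frac{JW^2}L+\frac1L\sum_j\min(1,2^{J-j})\,\beta_j.$$
Fix $\theta>0$ and take $L=\theta J$. By (\ref{W}) and the bound on $\|b_j\|_1$,
\begin{equation}\label{var}
\limsup_{J\to\infty}\frac1J\iint|\dot\FF|\,dt\,d\pi\lesssim\theta.
\end{equation}
Let $\delta>0$. At a time where $|z'-z|\ge\delta$ and $W\le c_0L$, $\chi(Y_k)\ne0$ implies $|Y_k^0|\le\frac54$, hence $2^k\lesssim L/\delta$. For large $J$ we then have $\FF\le J/2$ at this time, and so $\int|\dot\FF|\,dt\ge J/2$. By (\ref{W}) the $dt\,d\pi$-measure of $\{W>c_0L\}$ tends to zero. Therefore (\ref{var}) shows that $\{|z'-z|\ge\delta\}$ has measure $O(\theta)$. Since $\theta$ and $\delta$ are arbitrary, the proof is complete.
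\ep

\section{The geodesic flow}\label{flow}

From now on we treat (T) and (N) together. Let $\OO^+=\OO\cup\{\infty\}$ be the one-point compactification, $d$ a metric on it, and $\CC=C(\R,\OO^+)$. A geodesic on an open interval containing $0$ is called {\em maximal} if it tends to $\infty$ at each finite endpoint. Extending it by $\infty$ we regard it as an element of $\CC$.

\bd
A regular family is a finite Borel measure $P$ on $\CC$, concentrated on maximal geodesics with $z(0)\in\PP$, which satisfies (\ref{compr}) for every compact interval and every compact $B\subseteq\OO$, with $C$ depending on these. A geodesic flow on $\PP$ is a Borel map $z\mapsto(\Phi_\tau(z))_\tau$ from $\PP$ to $\CC$ with $\Phi_0(z)=z$ which maps $\nu|_{K\cap\PP}$ to a regular family for each compact $K\subseteq\OO$. We put $I_z=\{\tau:\Phi_\tau(z)\ne\infty\}$ and $D_\tau=\{z\in\PP:\tau\in I_z\}$.
\et

\bd\label{reg}
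A regularization of $g$ is a net $(g_\eps^{ab})_\eps$ of smooth symmetric tensor fields which converges to $g^{-1}$ in $H^1_\loc$, and in case (N) also locally uniformly. By $\Phi^\eps$ we denote the maximal Hamiltonian flow of $H_\eps=\frac12g_\eps^{ab}p_ap_b$ on $\OO$, extended by $\infty$.
\et

Regularizations are obtained, for instance, by mollifying $g^{-1}$. In case (N) initial data have to be moved to the light cone of $H_\eps$. We fix a smooth field of timelike lines in $T^*X$ and let $\iota_\eps(z)$ be the nearest zero of $H_\eps$ on the parallel line through $z$. On any compact subset of $\PP$ this is well defined for small $\eps$. In case (T) we put $\iota_\eps(z)=z$.

\bt\label{main}
Let $g$ be a gt-metric whose trace-free Ricci tensor is a measure. Then in both cases (T) and (N) the following statements hold.
\begin{itemize}
\item[(i)] There is a geodesic flow $\Phi$ on $\PP$, and every regular family is concentrated on its flow lines. In particular, $\Phi$ is unique up to a $\nu$-null set.
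\item[(ii)] For each $\tau$ and almost all $z\in D_\tau$ we have $H(\Phi_\tau z)=H(z)$ and $\Phi_\sigma(\Phi_\tau z)=\Phi_{\sigma+\tau}(z)$ for all $\sigma$. Moreover, $\Phi_\tau$ maps $\nu|_{D_\tau}$ to $\nu|_{D_{-\tau}}$.
\item[(iii)] For every regularization, every compact $K\subseteq\OO$, every compact interval $I\ni0$ and every $\delta>0$,
$$\lim_{\eps\to0}\nu\Big\{z\in K\cap\PP:\ I\subseteq I_z,\ \sup_{\tau\in I}d\big(\Phi^\eps_\tau(\iota_\eps z),\Phi_\tau(z)\big)>\delta\Big\}=0.$$
\end{itemize}
\et

\pr {\em Step 1: In a regular family the curve is determined by its initial value.} Disintegrate a regular family as $P=\int P_{z_0}\,dP_0(z_0)$ with respect to $z(0)$, and let $\pi=\int P_{z_0}\otimes P_{z_0}\,dP_0(z_0)$. Both marginals of $\pi$ equal $P$. Cover $\OO$ in case (T), and $\PP$ in case (N), by the interiors of countably many sets $B$ as in Section \ref{timelike} respectively \ref{null}.

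Two distinct maximal geodesics with the same initial value first separate at some time $\tau_*$, at a point of $\OO$. By the symmetry $(\tau,p)\mapsto(-\tau,-p)$ it suffices to consider separation towards the future, with $\tau_*\ge0$. Then there are rational numbers $0\le\tau_0\le\tau_*<\tau_1$ and one of the sets $B$ such that on $[\tau_0,\tau_1]$ both curves lie in $B$, agree at $\tau_0$, and are not identical. In case (T), Lemma \ref{chain} shows that almost every curve satisfies $H\le-c$ almost everywhere, for some rational $c>0$. There are countably many choices of $\tau_0,\tau_1,B,c$. For each of them the corresponding part of $\pi$ is a coupling, and so it vanishes by Theorem \ref{uniqT} respectively \ref{uniqN}. Hence almost all $P_{z_0}$ are Dirac measures. Applying this to the sum of two regular families we see that they assign the same curve to almost every common initial value.

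{\em Step 2: Limits of regularized flows.} Fix a regularization and a compact set $K\subseteq\PP$. Let $P_\eps$ be the image of $\nu|_K$ in $\CC$ under $z\mapsto\Phi^\eps(\iota_\eps z)$. In case (T), $\Phi^\eps$ preserves $\nu_\eps:=\nu$. In case (N) it preserves the measure $\nu_\eps=\delta(H_\eps)\,dx\,dp$ on the regular part of $\{H_\eps=0\}$. By locally uniform convergence of the coefficients, $\nu_\eps\to\nu$ vaguely, and $\iota_\eps$ maps $\nu|_K$ to a measure bounded by $(1+o(1))\nu_\eps$. So in both cases the law of $z(\tau)$ under $P_\eps$ is at most $(1+o(1))\nu_\eps$ on $\OO$, for all $\tau$.

Let $\phi\in\D(\OO)$ be supported over a chart and put $\phi(\infty)=0$. The derivative of $\phi$ along $\Phi^\eps$ is a finite sum $\sum_lc_{l,\eps}(x)\phi_l(z)$. Here $\phi_l\in\D(\OO)$, and the $c_{l,\eps}$ are components of $g_\eps^{ab}$ and of its derivatives, which converge in $L^2_\loc$. Consequently $\int\|\phi\circ z\|^2_{H^1(-T,T)}\,dP_\eps$ stays bounded for each $T$. Countably many such $\phi$ separate the points of $\OO^+$, so $(P_\eps)$ is tight along every sequence $\eps\to0$.

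Let $P$ be a limit point. Under $P$ the law of $z(0)$ is $\nu|_K$, and that of $z(\tau)$ is at most $\nu$ on $\OO$. Replace the $c_{l,\eps}$ and their limits by continuous functions which are close to these limits in $L^2$. By the bounds on the laws of $z(\tau)$ the resulting errors are small in mean, both for $P$ and for $P_\eps$ with small $\eps$. Passing to the limit we find that
$$\phi(z(\tau))-\phi(z(0))=\int_0^\tau(\Xi\phi)(z(\sigma))\,d\sigma$$
for all $\tau$ and $P$-almost all $z$. Hence almost every $z$ is a maximal geodesic on the component of $0$ in $\{\tau:z(\tau)\ne\infty\}$. Setting $z=\infty$ outside this component we obtain a regular family.

We now exhaust $\PP$, up to a null set, by compact sets $K$. By Step 1 the families just constructed are given by a single Borel map $\Phi$, which does not depend on the regularization or on the limit point. The image of $\nu|_{D_\tau}$ under $\Phi_\tau$ is at most $\nu$. Together with Step 1 this proves (i).

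{\em Step 3: Proof of (ii).} Conservation of $H$ follows from Lemma \ref{chain}. The curves $\sigma\mapsto\Phi_{\sigma+\tau}(z)$, $z\in K\cap D_\tau$, therefore form a regular family, and (i) gives the group law. In particular, up to null sets $\Phi_\tau:D_\tau\to D_{-\tau}$ and $\Phi_{-\tau}$ are inverse to each other. Both map the respective restriction of $\nu$ to a measure bounded by $\nu$, so both preserve it.

{\em Step 4: Proof of (iii).} By Lusin's theorem we may assume that $K\subseteq\PP$, that $I\subseteq I_z$ for $z\in K$, and that $\Phi$ is continuous on $K$. Then $(z_0,z)\mapsto\sup_Id(z(\tau),\Phi_\tau(z_0))$ is bounded and continuous on $K\times\CC$. By Step 2 it vanishes almost everywhere with respect to every limit point of the joint laws of $(z_0,\Phi^\eps(\iota_\eps z_0))$. So its integral with respect to these laws tends to zero.
\ep

\section{Association}\label{assoc}

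Let $[(g_\eps)_\eps]$ be a generalized metric in the sense of \cite{curvature} whose inverse is represented by a regularization of $g$. This is the case if $g$ is a continuous gt-metric and $g_\eps$ arises from the usual embedding by chartwise convolution (cf.\ \cite{SV}). Indeed, $g_\eps\to g$ locally uniformly and in $H^1_\loc$, and both properties pass to the inverses. The flow lines of $\Phi^\eps$ are then the geodesics of $g_\eps$.

In \cite{KSV}, Sec.\ 6, manifold-valued nets are compared through their compositions with smooth functions, and $0$-association is shown to amount to locally uniform convergence (Prop.\ 6.2 there). In these terms we obtain the following.

\bc
Under the assumptions of Theorem \ref{main} we have, for every regularization:
\begin{itemize}
\item[(i)] For each $f\in\D(\OO)$, $f\circ\Phi^\eps\circ\iota_\eps\to f\circ\Phi$ in $L^1(d\tau\,d\nu)$ on the intersection of $\{(\tau,z):z\in\PP,\ \tau\in I_z\}$ with any compact subset of $\R\times\OO$.
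\item[(ii)] Every sequence $\eps\to0$ has a subsequence along which, for almost all $z\in\PP$, $\Phi^\eps(\iota_\eps z)$ converges to $\Phi(z)$ locally uniformly on $I_z$.
\end{itemize}
\et

\pr Apply Theorem \ref{main} (iii) to all intervals with rational endpoints and to an exhaustion of $\OO$. A diagonal argument gives (ii), and (i) follows by dominated convergence.
\ep

We do not know whether the passage to a subsequence in (ii) can be avoided for convolutions. Nor do our arguments apply to spacelike geodesics, or to null geodesics of general discontinuous metrics. Two other restrictions in Theorem \ref{main} are necessary, as we now show by means of the pp-waves
\begin{equation}\label{pp}
ds^2=2U(u,x)\,du^2-du\,dv+dx^2+dy^2.
\end{equation}
Here $\Ric=-\pa_x^2U\,du^2$. If $u$ is not constant along a geodesic then it is an affine parameter, and $x''=\pa_xU(u,x)$.

\bex
For $U=|x|^{3/2}$ the Ricci tensor is locally integrable, but the data $x=x'=0$ admit infinitely many solutions. So an exceptional set of initial data has to be allowed.
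\et

\bex
We construct a continuous gt-metric (\ref{pp}) with $\Ric\in W^{-\delta,1}_\loc$ for all $\delta>0$, and a regularization whose timelike and null geodesic flows have no subsequence converging locally in measure. Put
$$t_j=-\sum_{i\ge j}i^{-2},\qquad\sigma_j=2^{-j}j^{-4},\qquad\kappa_j=\sum_{1\le i<j}2^{i+1}i^{-2},$$
so that $\kappa_j$ is comparable to $2^jj^{-2}$. Let $\beta\in\D((0,1))$ be nonnegative with integral one. Let $Q_j$ be smooth and $2\pi$-periodic with $Q_j(\theta)=\theta^2/2$ for $|\theta|\le\pi-j^{-2}$, $|Q_j|+|Q_j'|\lesssim1$ and $|Q_j''|\lesssim j^2$. For a large $j_0$ we set
$$U=\sum_{j\ge j_0}U_j,\qquad U_j(u,x)=\frac1{2^j\kappa_j\sigma_j}\,\beta\Big(\frac{u-t_j}{\sigma_j}\Big)\,Q_j(2^jx).$$
The derivatives of $U_j$ of order $l\le2$ are $O(j^C2^{j(l-1)})$ and are supported in a $u$-interval of length $\sigma_j$. Hence the series converges uniformly, in $H^1_\loc$ and, by interpolation, in $W^{2-\delta,1}_\loc$. Its partial sums define a regularization.

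Let $(x_j,x_j')$ be the data at $u=t_j$ of a solution of $x''=\pa_xU$ with $(x_{j_0},x'_{j_0})\in[-1,1]^2$. For large $j_0$ the solution stays in $[-2,2]^2$, and
$$\kappa_j(x'_{j+1}-x'_j)=Q_j'(2^jx_j)+O(j^{-2}),\qquad x_{j+1}=x_j+j^{-2}x'_{j+1}+O(\sigma_j/\kappa_j).$$
For the phases $\Theta_j=2^jx_j-\kappa_jx_j'$ this means
$$\Theta_{j+1}-\Theta_j=2^jx_j-Q_j'(2^jx_j)+O(j^{-2}).$$
The evolution preserves area, so $2^jx_j-Q_j'(2^jx_j)\in2\pi\Z$ outside a set of data of area $O(j^{-2})$. Therefore, outside a set of area $O(1/j_0)$, we have $\Theta_j-\Theta_{j_0}\in2\pi\Z+O(1/j_0)$ for all $j$.

Let $\Psi_j$ be the solution map from $u=t_{j_0}$ to $u=0$ for the profile $\sum_{j_0\le i<j}U_i$. Let $f=\vartheta e^{i\Theta_{j_0}}$, where $\vartheta\ge0$ is a fixed continuous function of integral one supported in $[-1,1]^2$. If $j_0$ is large, then for all $j\ge j_0$
$$\Big|\int f\circ\Psi_j^{-1}(x,x')\;e^{-i(2^j(x+t_jx')-\kappa_jx')}\,dx\,dx'\Big|\ge\frac12.$$
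The exponentials tend weakly to zero, so no subsequence of $f\circ\Psi_j^{-1}$ converges in $L^1$. These functions are uniformly bounded and supported in a fixed compact set. Hence no subsequence of $\Psi_j^{-1}$ converges locally in measure.

All approximating metrics equal the Minkowski metric outside the slab $t_{j_0}\le u\le0$. Since $\sum_j\sigma_j\|\pa U_j\|_\infty<\infty$, their geodesics cross the slab within bounded regions of phase space, uniformly in $j$. Every value of $(x,x')$ occurs both for timelike and for null geodesics. By Fubini's theorem, in neither case does a subsequence of the flows converge locally in measure on the data in $\{u>0\}$ which move towards the slab.
\et

\end{document}
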